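\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{$C^m$ Semialgebraic Sections in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper proves, in every dimension, the conjecture on semialgebraic sections whose planar case was established by Fefferman and Luli \cite{FL}.

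A subset of $\R^n$ is \emph{semialgebraic} if it is a finite Boolean combination of sets $\{P>0\}$ with $P$ a polynomial, and a map is semialgebraic if its graph is. Throughout, $m\ge0$ and $n,D\ge1$ are fixed integers, and $C^m_{loc}(\R^n,\R^D)$ is the space of $m$ times continuously differentiable maps, with no condition at infinity.

Two questions lie behind the conjecture.

\begin{problem}[Semialgebraic Whitney Problem]\label{p1}
If a semialgebraic function on $E\subset\R^n$ has a $C^m_{loc}$ extension to $\R^n$, must it have one that is also semialgebraic?
\end{problem}

\begin{problem}[Linear Equations]\label{p2}
Let the matrix $A(x)$ and the vector $f(x)$ be semialgebraic in $x\in\R^n$. If $A(x)F(x)=f(x)$ has a $C^m_{loc}$ solution $F$, must it have one that is also semialgebraic?
\end{problem}

The language of \cite{FL} covers both. Let $\cP$ be the space of real polynomials of degree at most $m$ on $\R^n$, and let $J_xF$ be the Taylor polynomial of order $m$ of $F$ at $x$. The product $S\odot_xP=J_x(SP)$ makes $\cP^D$ a module over $(\cP,\odot_x)$. A \emph{bundle} over $E\subset\R^n$ assigns to each $x\in E$ a coset $H(x)$ of a submodule of $\cP^D$. It is semialgebraic if $\{(x,P):x\in E,\ P\in H(x)\}$ is. A \emph{section} is an $F\in C^m_{loc}(\R^n,\R^D)$ with $J_xF\in H(x)$ for every $x\in E$. Problems \ref{p1} and \ref{p2} concern fibers of the form $\{P:A(x)P(x)=f(x)\}$.

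\begin{problem}\label{p3}
Must a semialgebraic bundle with a section have a semialgebraic section?
\end{problem}

The answer to all three problems is yes.

\begin{theorem}\label{t1}
For all $m$, $n$ and $D$, every semialgebraic bundle that has a $C^m_{loc}$ section has a semialgebraic $C^m_{loc}$ section.
\end{theorem}

Our proof also handles inequalities, parameters and general o-minimal structures. Fix an o-minimal expansion of the real field, and let \emph{definable} mean definable in it with real parameters. The reader may take this word to mean semialgebraic. Call $\cK=(K(x))_{x\in E}$ a \emph{convex bundle} if each $K(x)\subset\cP^D$ is convex (possibly empty, not necessarily closed) and
\begin{equation}\label{cb}
P+S\odot_x(P'-P'')\in K(x)\quad\text{for }P,P',P''\in K(x),\ S\in\cP,\ S(x)=0.
\end{equation}
Sections and definability are understood as for bundles. Every bundle is a convex bundle. So is $K(x)=\{P:P(x)\in C(x)\}$, for arbitrary convex sets $C(x)\subset\R^D$. Thus convex selection, nonnegative extension, and systems of strict or non-strict linear inequalities are all included. Theorem \ref{t1} is a special case of the next result.

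\begin{theorem}\label{t2}
Let $(\cK_t)_{t\in T}$ be a definable family of convex bundles, and let $T^*$ be the set of $t$ for which $\cK_t$ has a section.
\begin{itemize}
\item[(a)] The set $T^*$ is definable, and there is a definable family $(F_t)_{t\in T^*}$ in which $F_t$ is a section of $\cK_t$.
\item[(b)] Every section of $\cK_t$ is a limit of definable sections, in the sense of $C^m$ convergence on compact sets.
\end{itemize}
\end{theorem}

Semialgebraic bundles of bounded complexity form a semialgebraic family. So (a) bounds the complexity of the section in Theorem \ref{t1} in terms of $m,n,D$ and the complexity of the bundle.

Condition \eqref{cb} cannot be omitted, as the constraint $F'(x)=1/(1+x^2)$ shows \cite{BC}. Nor can we allow $m=\infty$. The function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$ has no semialgebraic $C^\infty$ extension, since such an extension would be analytic.

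There is also a version with estimates. A \emph{modulus} is a continuous concave function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. The $C^{m,\omega}$ norm controls the derivatives of order at most $m$ and the $\omega$-H\"older seminorms of those of order $m$.

\begin{theorem}\label{t3}
Let $(\cK_t)_{t\in T}$ be a definable family of convex bundles with closed fibers, and $(\omega_t)_{t\in T}$ a definable family of moduli. Suppose each $\cK_t$ has a section of $C^{m,\omega_t}(\R^n)$ norm at most $1$. Then there is a definable family of sections $F_t$ whose $C^{m,\omega_t}(\R^n)$ norms are bounded independently of $t$.
\end{theorem}

The bound we obtain depends on the family, and not only on $m,n,D$.

Here is an outline of the proof. Fefferman's method for Whitney's problem constructs local solutions on infinitely many Calder\'on--Zygmund cubes and adds them with a partition of unity. That sum destroys semialgebraicity. We work instead with a definable family of local sections $F_y$, one on each ball $B(y,\rho(y))$, and we rely on two facts.

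\begin{description}
\item[(A)] If a definable function $F_y(x)$ is bounded in $C^{m,\omega}$ as a function of $x$, then it is bounded in $C^{m,\omega}$ as a function of $(x,y)$, once $y$ is confined to a suitable ball of definite size. The range of $x$ is not reduced, and no derivative is lost.
\item[(B)] If the $F_y$ are sections and $F_y(x)$ is $C^m$ in $(x,y)$, then $x\mapsto F_{\phi(x)}(x)$ is a section for every $C^m$ map $\phi$.
\end{description}

We take $\phi(x)=x+r(x)v$, where $r$ is a regularization of $\rho$ and $v$ runs through a fixed finite set. By (A), some $v$ gives good estimates near each point. By (B), we obtain finitely many definable sections, which a finite partition of unity joins together. We then give a version of Fefferman's induction in which this is the only patching needed. That proves Theorem \ref{t3}. Theorem \ref{t2} follows after we construct a suitable definable modulus.

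We turn to earlier work. Problem \ref{p1} was posed by Bierstone and Milman, and Problem \ref{p2} by Fefferman and Koll\'ar \cite{FK}, who treated $m=0$ for polynomial data. Aschenbrenner and Thamrongthanyalak \cite{AT} solved Problem \ref{p1} for $m=1$ and Problem \ref{p2} for $m=0$ in o-minimal structures. Bierstone, Campesato and Milman \cite{BCM} solved both in all dimensions with a loss of derivatives. Without such a loss, Problem \ref{p3} was solved for $n=2$ in \cite{FL}, and recently for $\dim E=1$ by Bierstone and Campesato \cite{BC}, who leave the general case open. Jiang and Luli \cite{JL} obtained semialgebraic solutions of linear inequalities in one variable with Nash right-hand sides. Parusi\'nski and Rainer proved the cases of Theorem \ref{t3} concerning $C^{1,\omega}$ extension and Lipschitz or H\"older selection from affine sets \cite{PR1}, and the case of fully prescribed jets \cite{PR2}. The latter builds on the definable Whitney extension theorem of Kurdyka and Paw\l ucki \cite{KPaw}.

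Section \ref{s6} owes its plan to Fefferman \cite{F1,F2} and Fefferman--Israel--Luli \cite{FIL}. The induction on monotonic sets of multiindices, the transport of jets by Helly's theorem, and the use of a modulus with a separate Lipschitz term come from those papers. Our use of compactness there is in the spirit of \cite{CFIK}. Other debts are noted where they occur. The main new ingredient is the patching procedure based on (A) and (B).

\section{Notation and Preliminaries}

We freely use $C^p$ cell decomposition, dimension theory, uniform finiteness and definable choice \cite{vdD}. We also use Helly's theorem: a family of compact convex subsets of $\R^N$ has a common point if every $N+1$ of them do.

\emph{Convention on parameters.} All definable data may depend definably on a parameter $t\in T$, which is usually not displayed. An object we construct is called definable if it is definable jointly with $t$. The letters $c,C$ denote positive constants that may depend on the given families but not on $t$. We often apply a lemma after adjoining further variables to $t$, and its constants are then independent of those variables too. For a definable function, being $C^m$, being a section and obeying a norm bound are first-order conditions. Hence the choices of points, balls and jets below can be made definably, and we always make them so.

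We put $K(x)=\cP^D$ for $x\notin E$, so that $E=\R^n$. A \emph{section over} an open set $U$ is a $C^m$ map on $U$ with $J_xF\in K(x)$ for $x\in U$. Let $L(x)$ be the span of $K(x)-K(x)$, and $L_0(x)$ the span of the products $S\odot_xQ$ with $S(x)=0$ and $Q\in L(x)$. Then \eqref{cb} says that $K(x)+L_0(x)=K(x)$. Fiberwise intersections of convex bundles are convex bundles, and so is the fiberwise closure $\overline\cK$.

Suppose $P_1,\dots,P_q\in K(x)$, and let $\theta_i\ge0$ be $C^m$ functions with sum $1$ near $x$. Then
\begin{equation}\label{pu}
J_x\Big(\sum\theta_iP_i\Big)=\sum\theta_i(x)P_i+\sum\big(J_x\theta_i-\theta_i(x)\big)\odot_x(P_i-P_1)\in K(x).
\end{equation}
So sections can be joined by partitions of unity.

Let $\cI$ be the set of pairs $a=(\alpha,j)$ with $|\alpha|\le m$ and $1\le j\le D$. Write $|a|=|\alpha|$, $\partial^aF=\partial^\alpha F_j$ and $N=\#\cI=\dim\cP^D$. A \emph{field} on a finite set $X\subset\R^n$ is a family $(P^z)_{z\in X}$ in $\cP^D$. It is \emph{in} $\cK$ if $P^z\in K(z)$ for each $z$. For distinct $z,z'\in X$ we set
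\[
e(z,z')=\max_{a\in\cI}\frac{|\partial^a(P^z-P^{z'})(z)|}{|z-z'|^{m-|a|}}.
\]
Given a function $\mu$, we write $e\le\mu$ if $e(z,z')\le\mu(|z-z'|)$ for all such $z,z'$.

Given a modulus $\omega$, a point $x$ and a scale $\delta>0$, define
\[
[P]^a_{x,\delta}=\frac{\partial^aP(x)}{\omega(\delta)\delta^{m-|a|}},\qquad |P|_{x,\delta}=\max_{a\in\cI}\big|[P]^a_{x,\delta}\big|.
\]
Since $\omega(s)$ is nondecreasing and $\omega(s)/s$ is nonincreasing,
\begin{equation}\label{n1}
|P|_{x,\lambda\delta}\le|P|_{x,\delta}\le\lambda^{m+1}|P|_{x,\lambda\delta}\qquad(\lambda\ge1).
\end{equation}
Expanding $P$ about $x$ gives
\begin{equation}\label{n2}
\big|[P]^a_{y,\delta}-[P]^a_{x,\delta}\big|\le C(m,n)\frac{|x-y|}{\delta}|P|_{x,\delta}\qquad(|x-y|\le\delta).
\end{equation}
Thus changing $\delta$ by a bounded factor, or moving $x$ by $O(\delta)$, gives an equivalent norm. We use this without comment. For a $C^m$ map $F$ on an open convex set $U$, put
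\[
\langle F\rangle_U=\max_{|a|=m}\,\sup_{x\ne y}\frac{|\partial^aF(x)-\partial^aF(y)|}{\omega(|x-y|)},\qquad
\|F\|_{U,\delta}=\sup_{x\in U}|J_xF|_{x,\delta}+\langle F\rangle_U.
\]
The $C^{m,\omega}(U)$ norm is $\|F\|_{U,1}$. By Taylor's theorem,
\begin{equation}\label{tay}
|J_xF-J_yF|_{x,|x-y|}\le C\langle F\rangle_U\qquad(x\neq y\text{ in }U).
\end{equation}
If $\tilde F(u)=F(z+\delta u)/(\omega(\delta)\delta^m)$, then $\|F\|_{U,\delta}$ is the $C^{m,\tilde\omega}$ norm of $\tilde F$ for the modulus $\tilde\omega(s)=\omega(\delta s)/\omega(\delta)$. We call this \emph{rescaling}. Every modulus is at least $\min(s,1)$. Hence, on convex sets of diameter $O(\delta)$, the following operations increase $\|\cdot\|_{\cdot,\delta}$ by at most a bounded factor:
\begin{itemize}
\item multiplication by $\theta$, where $|\partial^\alpha\theta|\le C\delta^{-|\alpha|}$ for $|\alpha|\le m+1$;
\item composition with $\phi$, where $|\partial^\alpha\phi|\le C\delta^{1-|\alpha|}$ for $1\le|\alpha|\le m+1$.
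\end{itemize}

\section{Tools}

\subsection{Large Balls in Definable Covers}

In this section, balls denoted $B$ or $B'$ are open and have radius between $c$ and $C$. To \emph{shrink} such a ball is to replace it by a ball of radius $c'$ inside it, not necessarily concentric.

\begin{lemma}\label{ball}
Let $B'\subset\R^k$. Each of the following holds after shrinking $B'$.
\begin{itemize}
\item[(a)] If definable sets $X_1,\dots,X_q$ cover $B'$, then one of them contains $B'$.
\item[(b)] If $h:B'\to\R^d$ is definable and $|h|\le C$, then $h$ is $C^1$ and $|\nabla h|\le C'$.
\item[(c)] If $g$ is definable on $W\times B'$ with $W\subset\R^d$ open, then for each $y\in B'$ the function $g$ is $C^1$ near $(x,y)$ for a dense set of $x\in W$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) we may work in $(0,1)^k$ and use induction on $k$, the case $k=0$ being trivial. By uniform finiteness there is $\nu$ such that the traces of the $X_i$ on any vertical segment have fewer than $\nu$ boundary points in all. Cut $(0,1)$ into $\nu$ equal open intervals $I_j$. The sets $\{y':\{y'\}\times I_j\subset X_i\}$ then cover $(0,1)^{k-1}$, and one of them contains a cube of side $c$.

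For (b), adjoin a parameter $\Lambda>0$. Cover $B'$ by the set where $h$ is not locally $C^1$, the set where it is and all $|\partial_ih_j|\le\Lambda$, and the sets where it is and $\partial_ih_j>\Lambda$, or $\partial_ih_j<-\Lambda$. One of these contains a ball whose radius $c$ is independent of $\Lambda$. The first set has empty interior, and the sets of the last kind are excluded if $\Lambda>C/c$.

In (c), the set where $g$ is not locally $C^1$ has dimension less than $d+k$. So the $y$ over which its fiber has interior form a set with empty interior. Apply (a) to this set and its complement.
\end{proof}

\subsection{Regularization of Lipschitz Functions}

We need the following known result.

\begin{theorem}[\cite{KP,PR2}]\label{known}
Let $g:\R^n\to\R$ be definable and $C$-Lipschitz. There is a set $Y=\bigcup_{i=1}^q\{u_i=0\}$ outside which $g$ is $C^{m+1}$ and
\[
|\partial^\alpha g(x)|\le C'\dist(x,Y)^{1-|\alpha|}\qquad(1\le|\alpha|\le m+1).
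\]
Here $u_i=x_n-\varphi_i(x_1,\dots,x_{n-1})$ in an orthonormal coordinate system depending only on $i$, and $\varphi_i$ is definable and $C'$-Lipschitz on $\R^{n-1}$. The numbers $q$ and $C'$ are independent of the parameter.
\end{theorem}

Indeed, the estimate holds for some closed definable $Y$ of dimension less than $n$, by the uniform version of Gromov's inequality in \cite[Section 2.3]{PR2}. By \cite[Proposition 1.4]{KP}, that set is a finite union of L-regular cells with uniform constants, each of them a Lipschitz graph. Extend the last component of each graphing map to $\R^{n-1}$ by McShane's formula. This enlarges $Y$, which preserves the estimate.

For semialgebraic distance functions, results like the next two are due to Kocel-Cynk, Paw\l ucki and Valette \cite{KPV}. We give proofs because we need uniformity in parameters. Fix a semialgebraic $C^{m+1}$ function $\chi:\R\to[0,1]$ that equals $0$ on $[-1,1]$ and $1$ outside $(-2,2)$.

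\begin{lemma}\label{reg}
Let $g:\R^n\to\R$ be definable and $C$-Lipschitz. There is a definable $C^{m+1}$ function $g^*(x,s)$ on $\R^n\times(0,\infty)$ with
\[
|g^*(x,s)-g(x)|\le\frac s2,\qquad|\partial_sg^*|\le\frac12,\qquad|\partial^\alpha_{x,s}g^*|\le C's^{1-|\alpha|}\quad(1\le|\alpha|\le m+1).
\]
\end{lemma}

\begin{proof}
It suffices to get $C'$ in place of $1/2$, since we may then replace $s$ by $cs$. We use induction on $n$, the case $n=0$ being trivial. Take $Y$ and $u_i$ from Theorem \ref{known}, and let $u_i^*=x_n-\varphi_i^*$. Note that $|u_i|$ lies between the distance to $\{u_i=0\}$ and $C$ times that distance.

By Lemma \ref{ball}(a), with $(x,s)$ adjoined to the parameter, each ball $B(x,s)$ contains a ball of radius $cs$ that misses $Y$. So there are a constant $\eta>0$ and a fixed finite set $\mathcal V\subset B(0,1)$ such that, for every $(x,s)$, some $v\in\mathcal V$ has $\dist(x+sv,Y)\ge3\eta s$. The function
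\[
\psi(x,s)=\prod_i\chi\Big(\frac{u_i^*(x,\eta s)}{\eta s}\Big)
\]
equals $1$ where $\dist(x,Y)\ge3\eta s$, vanishes where $\dist(x,Y)\le cs$, and satisfies $|\partial^\alpha\psi|\le Cs^{-|\alpha|}$. Put
\[
g^*(x,s)=\frac{\sum_{v\in\mathcal V}\psi(x+sv,s)\,g(x+sv)}{\sum_{v\in\mathcal V}\psi(x+sv,s)}.
\]
The denominator is at least $1$. To check the estimates at $(x_0,s_0)$, subtract the constant $g(x_0)$ from $g$. For every $v$ whose weight does not vanish identically near $(x_0,s_0)$, we then have $|\partial^\alpha_{x,s}[g(x+sv)]|\le Cs^{1-|\alpha|}$ at that point, for $0\le|\alpha|\le m+1$. Leibniz's rule finishes the proof.
\end{proof}

\begin{corollary}\label{cut}
Let $\rho:\R^n\to[0,\infty)$ be definable and $1$-Lipschitz, and let $\Omega=\{\rho>0\}$.
\begin{itemize}
\item[(a)] There is a definable $C^{m+1}$ function $r$ on $\Omega$ with $\frac23\rho\le r\le2\rho$ and $|\partial^\alpha r|\le C\rho^{1-|\alpha|}$ for $|\alpha|\le m+1$.
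\item[(b)] Given a definable $Z\subset\Omega$ and a constant $\eta>0$, there is a definable $C^{m+1}$ function $\psi:\Omega\to[0,1]$ that equals $1$ on $Z$, vanishes where $\dist(x,Z)\ge\eta\rho(x)$, and satisfies $|\partial^\alpha\psi|\le C\rho^{-|\alpha|}$ for $|\alpha|\le m+1$.
\end{itemize}
\end{corollary}

\begin{proof}
For $x\in\Omega$, the function $s\mapsto s-\rho^*(x,s)$ has derivative at least $1/2$ and tends to $-\rho(x)$ as $s\to0$. Let $r(x)$ be its zero. Then $|r-\rho|\le r/2$, and implicit differentiation gives the rest of (a). In (b) we may assume $Z\ne\emptyset$. Take $g=\dist(\cdot,Z)$, $s(x)=\eta r(x)/5$ and $\psi(x)=1-\chi\big(g^*(x,s(x))/s(x)\big)$.
\end{proof}

\subsection{Smoothness with Respect to a Parameter}

The next lemma is a uniform form of the generic Lipschitz continuity of tame set-valued maps (compare \cite{DP}). The device of differentiating along a definable choice of bad points is familiar from \cite{K}.

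\begin{lemma}\label{haus}
Let $(S_y)_{y\in B'}$ be a definable family of nonempty subsets of $W=B(0,C)\subset\R^d$. After shrinking $B'$, every point of $S_y$ lies within $C'|y-y'|$ of a point of $S_{y'}$, for all $y,y'\in B'$.
\end{lemma}

\begin{proof}
The function $g(x,y)=\dist(x,S_y)$ is bounded on $W\times B'$ and $1$-Lipschitz in $x$. It suffices to make it $C$-Lipschitz in $(x,y)$. Let $G$ be the open set on which $g$ is locally $C^1$, and shrink $B'$ as in Lemma \ref{ball}(c). For each $y$, the function $g$ is now continuous at $(x,y)$ for a dense set of $x$. Being $1$-Lipschitz in $x$, it is continuous everywhere.

Adjoin a parameter $\Lambda$, and let $Y_\Lambda$ be the set of $y$ for which some $x=\xi(y)$ satisfies $(x,y)\in G$ and $|\nabla_yg(x,y)|>\Lambda$. By Lemma \ref{ball}(a), some ball of radius $c$ lies in $Y_\Lambda$ or in its complement. In the first case, Lemma \ref{ball}(b) gives a point where $\xi(y)$ and $g(\xi(y),y)$ both have derivatives bounded by $C$. By the chain rule, $|\nabla_yg(\xi(y),y)|\le C'$ there. As $C'$ is independent of $\Lambda$, this case is impossible for $\Lambda=C'$.

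So after shrinking $B'$ we have $|\nabla g|\le C$ on $G$. Almost every small translate of a segment meets the complement of $G$ in a definable null set, hence in a finite set. Since $g$ is continuous, it is $C$-Lipschitz on $W\times B'$.
\end{proof}

We can now prove fact (A) of the Introduction.

\begin{lemma}\label{joint}
Let $\omega$ be a definable modulus, and let $\Phi:B\times B'\to\R^d$ be definable, with $\|\Phi(\cdot,y)\|_{C^{m,\omega}(B)}\le C$ for all $y\in B'$. After shrinking $B'$, the map $\Phi$ is $C^m$ on $B\times B'$ and $\|\Phi\|_{C^{m,\omega}(B\times B')}\le C'$.
\end{lemma}

\begin{proof}
We center $B$ at the origin and use induction on $m$. For $y,y'\in B'$, write $\eta=|y-y'|$. If $m=0$, apply Lemma \ref{haus} to the graphs of the maps $\Phi(\cdot,y)$. It gives $|\Phi(x,y)-\Phi(x,y')|\le C\eta+C\omega(C\eta)\le C'\omega(\eta)$, as required.

Let $m\ge1$, and let $g$ be a component of $\partial_x^\alpha\Phi$ with $|\alpha|\le m-1$. Then $\|g(\cdot,y)\|_{C^{1,\omega}(B)}\le C$. For $x,x'\in B$ write
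\[
g(x',y)-g(x,y)=\xi\cdot(x'-x)+\lambda r,\qquad\xi=\nabla_xg(x,y),\quad r=|x'-x|,
\]
with $\lambda=0$ if $r=0$. Then $|\lambda|\le C\omega(r)$. Apply Lemma \ref{haus} to the sets
\[
S_y=\{(x,x',g(x,y),\xi,\lambda):x,x'\in B\}.
\]
Given $x,x',y,y'$, it yields a point $(\tilde x,\tilde x',g(\tilde x,y'),\tilde\xi,\tilde\lambda)$ of $S_{y'}$ within $C\eta$ of the displayed point of $S_y$. Put $\tilde r=|\tilde x'-\tilde x|$ and $u=g(\cdot,y')-g(\cdot,y)$. Since $g(\cdot,y')$ is $C$-Lipschitz, $|u(x)|\le C\eta$.

The segments $[x,\tilde x]$ and $[x',\tilde x']$ have length at most $C\eta$, and on them $\nabla_xg(\cdot,y')$ differs from $\tilde\xi$ by at most $C\omega(r+\eta)$. Hence
\[
g(x',y')-g(x,y')=\tilde\xi\cdot(x'-x)+\tilde\lambda\tilde r+O\big(\eta\,\omega(r+\eta)\big).
\]
Subtracting, we find
\begin{align*}
u(x')-u(x)&=(\tilde\xi-\xi)\cdot(x'-x)+(\tilde\lambda-\lambda)\tilde r+\lambda(\tilde r-r)+O\big(\eta\,\omega(r+\eta)\big)\\
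&=O\big(\eta\,\omega(r+\eta)\big).
\end{align*}

Shrink $B'$ again, as in Lemma \ref{ball}(c). Fix $y$, and let $q_h(x)$ be the difference quotient of $g$ at $(x,y)$ in the variable $y_i$, with step $h$. We have shown that
\[
|q_h(x)|\le C,\qquad|q_h(x)-q_h(x')|\le C\omega(|x-x'|+|h|).
\]
As $h\to0$, $q_h$ converges on a dense subset of $B$. By the second estimate it therefore converges uniformly on $B$, and the limit has $C^{0,\omega}$ norm at most $C$.

Do this for each of the finitely many $g$. Then the difference quotients of $\Phi$ in $y_i$ converge in $C^{m-1}(B)$. So $\partial_{y_i}\Phi$ exists everywhere and $\|\partial_{y_i}\Phi(\cdot,y)\|_{C^{m-1,\omega}(B)}\le C$. The induction hypothesis, applied to $(\Phi,\nabla_x\Phi,\nabla_y\Phi)$, completes the proof.
\end{proof}

We also need a qualitative version, for a single function.

\begin{corollary}\label{qual}
Let $\Phi$ be definable on $\R^n\times I$, with $I$ an open interval, and $C^m$ in $x$ for each $y\in I$. Given a ball $B$, there is an open interval $I'\subset I$ such that $\Phi$ is $C^m$ on $B\times I'$.
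\end{corollary}

\begin{proof}
Let $G=(\partial_x^\alpha\Phi)_{|\alpha|\le m}$, restricted to $x\in\overline B$. Pass to a subinterval on which $G$ is bounded, and then to one on which Lemma \ref{haus} holds for the graphs of the $G(\cdot,y)$. Each $G(\cdot,y)$ is uniformly continuous, so $y\mapsto G(\cdot,y)$ is now continuous in the supremum norm. For $y$ in a compact subinterval these maps are therefore equicontinuous. Take the least concave majorant of their common modulus of continuity, add $s\mapsto s$, and normalize. Lemma \ref{joint} applies with this definable modulus.
\end{proof}

\subsection{Substituting for the Parameter}

Here is fact (B).

\begin{lemma}\label{diag}
Let $\cK$ be a convex bundle. Suppose $F_y(x)$ is $C^m$ in $(x,y)$ near $(x_0,y_0)$, and $J_{x_0}F_y\in K(x_0)$ for all $y$ near $y_0$. Let $\phi$ be $C^m$ near $x_0$, with $\phi(x_0)=y_0$. Then $F(x)=F_{\phi(x)}(x)$ satisfies $J_{x_0}F\in K(x_0)$.
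\end{lemma}

\begin{proof}
Let $\pi_k$ denote truncation of Taylor expansions at $x_0$ to order $k$. Taylor's formula in $(x,y)$ gives
\[
J_{x_0}F=J_{x_0}F_{y_0}+\sum_{0<|\beta|\le m}\frac{1}{\beta!}S_\beta\odot_{x_0}R_\beta,
\]
where $S_\beta=J_{x_0}[(\phi-y_0)^\beta]$ and $R_\beta=\partial_y^\beta[\pi_{m-|\beta|}J_{x_0}F_y]$ at $y=y_0$. The last bracket takes its values in a fixed translate of $\pi_{m-|\beta|}L(x_0)$. Hence $R_\beta=\pi_{m-|\beta|}Q_\beta$ for some $Q_\beta\in L(x_0)$. Since $S_\beta$ vanishes to order $|\beta|$ at $x_0$, we have $S_\beta\odot_{x_0}R_\beta=S_\beta\odot_{x_0}Q_\beta\in L_0(x_0)$.
\end{proof}

\section{Preliminary Reductions}

In this section we derive the theorems of the Introduction from a definable finiteness principle.

\begin{lemma}[Main Lemma]\label{main}
There is $k^\#=k^\#(m,n,D)$ with the following property. Let $\cK$ be a definable convex bundle with closed fibers, and $\omega$ a definable modulus. Suppose every set of at most $k^\#$ points carries a field in $\cK$ with $e\le\omega$ and $|\partial^aP^z(z)|\le1$ for all $a,z$. Then $\cK$ has a definable section $F$ with $\|F\|_{C^{m,\omega}(\R^n)}\le C$.
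\end{lemma}

Recall that this is a statement about families. Theorem \ref{t3} follows from it at once, by \eqref{tay}, after multiplying the fibers by a small constant.

\subsection{A Definable Modulus}

\begin{lemma}\label{loc}
Let $(\cK_t)_{t\in T}$ be a definable family of convex bundles with closed fibers. There is a definable set $T'\subset T$ such that:
\begin{itemize}
\item $T'$ contains every $t$ for which $\cK_t$ has a compactly supported section of $C^m$ norm at most $1$;
\item the $\cK_t$ with $t\in T'$ have a definable family of sections of $C^m$ norm at most $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q=(k^\#)^2$. All numbers $\eps_i,d_i$ below lie in $(0,1]$. Let $\Sigma_q$ be the set of tuples $(\eps_i,d_i)_{i\le q}$ such that every set of at most $k^\#$ points carries a field in $\cK_t$ with
\[
|\partial^aP^z(z)|\le1,\qquad e\le1,\qquad e(z,z')\le\eps_i\ \text{ whenever }|z-z'|\le d_i.
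\]
For $l<q$, let $\Sigma_l$ consist of the tuples $(\eps_i,d_i)_{i\le l}$ that, for each $\eps_{l+1}$, extend to an element of $\Sigma_{l+1}$ by some choice of $d_{l+1}$. These sets are definable, and they are preserved when the $\eps_i$ increase or the $d_i$ decrease. Let $T'$ be the set of $t$ for which $\Sigma_0$ contains the empty tuple.

If $\cK_t$ has a compactly supported section of norm at most a small constant $c(m,n)$, then $t\in T'$, by Taylor's theorem and uniform continuity. This gives the first assertion after multiplying the fibers by that constant.

Let $t\in T'$. We construct definable nondecreasing functions $\eta_l:(0,1]\to(0,1]$ such that
\begin{equation}\label{eta}
(\eps_i,\eta_l(\eps_i))_{i\le l}\in\Sigma_l\quad\text{whenever }\eps_1\ge\dots\ge\eps_l.
\end{equation}
Start with $\eta_0=1$. Given $\eta_l$ and $\eps$, call $d$ \emph{admissible} if appending $(\eps,d)$ to $(\eps_i,\eta_l(\eps_i/2))_{i\le l}$ gives an element of $\Sigma_{l+1}$ for all $\eps_1\ge\dots\ge\eps_l\ge\eps$.

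To see that an admissible $d$ exists, round each $\eps_i$ down to a power of two, $\eps_i^*$. Only finitely many tuples $(\eps_i^*,\eta_l(\eps_i^*))_{i\le l}$ arise, and they lie in $\Sigma_l$. So a single pair $(\eps,d)$ extends all of them into $\Sigma_{l+1}$. This $d$ is admissible, because $\eps_i\ge\eps_i^*$ and $\eta_l(\eps_i/2)\le\eta_l(\eps_i^*)$. Let $d(\eps)$ be half the supremum of the admissible $d$. This function is definable and nondecreasing, and $\eta_{l+1}(\eps)=\min(\eta_l(\eps/2),d(\eps))$ satisfies \eqref{eta}.

Now put $\eta=\eta_q$ and
\[
\omega(s)=\min\Big(1,\ \inf_{0<\eps\le1}\big(\eps+s/\eta(\eps)\big)\Big).
\]
This is a definable modulus. If $s>0$ and $\omega(s)<1$, choose $\eps$ with $\eps+s/\eta(\eps)<\min(1,\omega(s)+s)$. Then $s<\eta(\eps)$ and $\eps<\omega(s)$, so $s\le\eta(\omega(s))$.

Given a set of at most $k^\#$ points, choose $s_1\ge\dots\ge s_q>0$ that include all its mutual distances. Applying \eqref{eta} with $\eps_i=\omega(s_i)$, we obtain a field as required in Lemma \ref{main}. That lemma gives the second assertion.
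\end{proof}

\subsection{Theorem \ref{t2} for Closed Fibers}

Apply Lemma \ref{loc}, with parameters $(t,R,M)$ where $R,M>0$, to the bundle whose fibers are $M^{-1}K_t(x)$ on $B(0,R)$ and $\cP^D$ elsewhere. Consider the definable set of $t$ such that for each $R$ there is an $M$ with $(t,R,M)\in T'$. It contains $T^*$, since a section can be multiplied by a cutoff function.

For $t$ in this set we obtain a definable family $F_R\in C^m_{loc}(\R^n,\R^D)$, in which $F_R$ is a section of $\cK_t$ over $B(0,R)$. Call $R$ \emph{bad} if $F_R(x)$ fails to be jointly $C^m$ near some point $(x,R)$ with $|x|\le R$. By Corollary \ref{qual}, the definable set of bad values contains no interval, so it is finite. Choose $R_0\ge1$ above all bad values, definably in $t$. Since $R_0+|x|^2>|x|$, Lemma \ref{diag} shows that
\[
F(x)=F_{R_0+|x|^2}(x)
\]
is a section of $\cK_t$. This proves (a).

For (b), fix $t$, a section $F$, a definable section $F^0$ and a radius $R$. Apply Lemma \ref{loc}, with parameters $(z,r,P,\eps)$, to the bundle over $B(0,1)$ whose fiber at $u$ is
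\[
\big\{Q\in\cP^D:P+\eps r^mQ\big((\cdot-z)/r\big)\in K_t(z+ru)\big\}.
\]
Let $\eps>0$, $|z|\le R+1$ and $P=J_zF$. The function $\eps^{-1}r^{-m}(F-P)(z+ru)$, multiplied by a fixed cutoff equal to $1$ on $B(0,1)$, is a section of this bundle. Its norm is at most $1$ if $r$ is small enough, uniformly in $z$. So $\cK_t$ has definable sections $F_z$ over $B(z,r)$ with $|\partial^\alpha(F_z-F)|\le C\eps r^{m-|\alpha|}$ for $|\alpha|\le m$, where $C$ is independent of $z$, $r$ and $\eps$.

Take the finitely many such $z$ in a lattice of mesh $cr$. Join these $F_z$ and $F^0$ by a semialgebraic $C^m$ partition of unity at scale $r$, giving $F^0$ weight zero on $B(0,R)$. The result is a definable section within $C\eps$ of $F$ in $C^m(B(0,R))$.

\subsection{Theorem \ref{t2} for Arbitrary Fibers}

This subsection is not needed for Theorems \ref{t1} and \ref{t3}. We write $\aff$ for affine hull and $\ri$ for relative interior, and we put $\dim\emptyset=-1$.

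Let $G(x)$ be the set of jets at $x$ of sections of $\overline\cK$ over neighborhoods of $x$. Apply the closed case, with parameters $(t,x,P,r)$, to $\overline\cK$ restricted to $B(x,r)$, with the fiber at $x$ intersected with $\{P\}$. We see that $G(x)$ is definable, and that each $P\in G(x)$ is the jet of a local section depending definably on $(t,x,P)$.

Put $K'(x)=K(x)\cap\aff G(x)$. If $F_1,F_2$ are local sections of $\overline\cK$ and $S(x)=0$, then by \eqref{pu} so is $\frac12(F_1+F_2)+S(F_1-F_2)$ near $x$. Thus $\aff G(x)$ satisfies \eqref{cb}. So $\cK'$ is a definable convex bundle with the same sections as $\cK$.

Iterating gives bundles $\cK^i$, with $\cK^0=\cK$. They stabilize, by the argument of Glaeser and Bierstone--Milman--Paw\l ucki \cite{BMP}, which we recall. Let $d_i(x)=\dim K^i(x)$. We have three facts.
\begin{itemize}
\item $K^{i+1}(x)$ depends only on the germ of $\cK^i$ at $x$.
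\item If $d_{i+1}(x)=d_i(x)$, then $K^{i+1}(x)=K^i(x)$.
\item $d_{i+1}(x)\le d_i(y)$ for $y$ near $x$, because sections with affinely independent jets at $x$ have affinely independent jets nearby.
\end{itemize}
We claim that if $d_{2j}(x)>N-j$, then $K^i(x)=K^{2j}(x)$ for all $i\ge2j$. This is vacuous for $j=0$. Assume it for $j$, and let $d_{2j+2}(x)\ge N-j$. For $y$ near $x$ we have $d_{2j+1}(y)\ge N-j$, so either $d_{2j}(y)>N-j$ or $d_{2j}(y)=d_{2j+1}(y)$. In both cases $K^{2j+1}(y)=K^{2j}(y)$. The first fact now gives the claim for $j+1$. Taking $j=N+2$, we may assume from here on that $\cK'=\cK$.

Discard the definable set of $t$ for which some fiber is empty. For the remaining $t$ we have $\aff G(x)=\aff K(x)\neq\emptyset$ for all $x$. We will find a definable section $F^1$ with $J_xF^1\in\ri K(x)$ for all $x$. That proves (a). It also proves (b): a section of $\cK$ is a limit of definable sections $F_\nu$ of $\overline\cK$, and $(1-1/\nu)F_\nu+F^1/\nu$ is a section of $\cK$.

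The bundle $\overline\cK$ has local sections everywhere. So it has a section, by \eqref{pu}, and hence a definable section $F^0$. For each $y$, choose $N+1$ local sections whose jets at $y$ affinely span $\aff K(y)$, and let $F'_y$ be their average. If $x$ is near $y$ and $\dim K(x)=\dim K(y)$, their jets at $x$ affinely span $\aff K(x)$, so $J_xF'_y\in\ri K(x)$. Put $F_y=F^0+\eps_y\theta_y(F'_y-F^0)$, where $\theta_y$ is a cutoff equal to $1$ near $y$ and $\eps_y>0$ is small. We thus obtain a definable family of sections of $\overline\cK$ with $\|F_y-F^0\|_{C^m}\le1$, and a definable $r(y)>0$, such that
\[
J_xF_y\in\ri K(x)\quad\text{if }|x-y|<r(y)\text{ and }\dim K(x)=\dim K(y).
\]

Partition $\R^n$ into cells $Y_1,\dots,Y_q$ on which $\dim K$ is constant and $r$ is continuous. Choose definable homeomorphisms $\phi_i:(0,1)^{n_i}\to Y_i$. After a finite partition of $T$, the numbers $q$ and $n_i$ do not depend on $t$.

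For $x\in Y_i$, the definable map $u\mapsto J_xF_{\phi_i(u)}$ sends a nonempty open set into $\ri K(x)$. In that set choose a closed cube of volume $v(x)>0$ on which the map is continuous. (If $n_i=0$, then $v(x)=1$.) The convex hull $\Theta(x)$ of the image of this cube is a compact subset of $\ri K(x)$. Set
\[
K''(x)=\lambda(x)\Theta(x)+(1-\lambda(x))\overline{K(x)},\qquad\lambda(x)=\frac{v(x)}{2q}.
\]
This set is closed, convex, contained in $\ri K(x)$, and invariant under translation by $L_0(x)$. So $\cK''$ is a definable convex bundle with closed fibers. The function
\[
\frac12F^0+\frac1{2q}\sum_{i=1}^q\int_{(0,1)^{n_i}}F_{\phi_i(u)}\,du
\]
is $C^m$ by dominated convergence, and it is a section of $\cK''$. By the closed case, $\cK''$ has a definable section $F^1$.

It remains to prove Lemma \ref{main}. From now on, $\cK$ is a definable convex bundle with closed fibers and $\omega$ is a definable modulus.

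\section{Patching a Family of Sections}

The following lemma takes the place of a Calder\'on--Zygmund partition of unity. The function $\rho$ in it is allowed to vanish.

\begin{lemma}\label{patch}
Let $\rho:\R^n\to[0,\infty)$ be $1$-Lipschitz. Let $U\subset U'$ be open sets, with $U$ convex and $B(x,\rho(x))\subset U'$ for $x\in U$. Suppose we are given:
\begin{itemize}
\item[(i)] jets $P_y\in K(y)$ for $y\in U'$, such that $|P_y-P_{y'}|_{y,\delta}\le C$ for every positive $\delta\ge\rho(y)+|y-y'|$;
\item[(ii)] for each $y\in U'$ with $\rho(y)>0$, a section $F_y$ over $B(y,\rho(y))$ with
\[
\|F_y-P_y\|_{B(y,\rho(y)),\rho(y)}\le C.
\]
\end{itemize}
If all these data are definable, then there is a definable section $F$ over $U$ such that $\langle F\rangle_U\le C'$, and $|J_xF-P_x|_{x,\delta}\le C'$ for $x\in U$ and every positive $\delta\ge\rho(x)$.
\end{lemma}

\begin{proof}
Let $U^+=U\cap\{\rho>0\}$, and take $r$ from Corollary \ref{cut}(a).

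\emph{Step 1: finitely many sections.} For $z\in U^+$ let $B_z=B(z,\rho(z)/4)$. If $y\in B_z$, then $B_z\subset B(y,\rho(y))$. So $\Phi_z(x,y)=F_y(x)-P_z(x)$ is defined on $B_z\times B_z$, and (i) and (ii) give $\|\Phi_z(\cdot,y)\|_{B_z,\rho(z)}\le C$. Rescale, adjoin $z$ to the parameter, and apply Lemma \ref{joint}. We obtain a ball $B'_z=B(\zeta(z),c_0\rho(z))\subset B_z$ such that
\begin{equation}\label{phi}
\|\Phi_z\|_{B_z\times B'_z,\rho(z)}\le C,
\end{equation}
where the norm is taken in all $2n$ variables.

Fix a finite $(c_0/4)$-net $\mathcal V$ of the unit ball. For $v\in\mathcal V$ put
\[
\phi_v(x)=x+r(x)v,\qquad Z_v=\{z\in U^+:|\phi_v(z)-\zeta(z)|\le c_0\rho(z)/2\}.
\]
The sets $Z_v$ cover $U^+$, because $|\zeta(z)-z|<r(z)\le2\rho(z)$. The map $\phi_v$ is $C$-Lipschitz on $B_z$. Hence there is a constant $c_1\le1/4$ such that $\phi_v$ maps $B(z,c_1\rho(z))$ into $B'_z$ for all $z\in Z_v$. On the union of these balls define
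\[
F^v(x)=F_{\phi_v(x)}(x).
\]
This formula does not involve $z$, but on each of the balls it equals $P_z(x)+\Phi_z(x,\phi_v(x))$. By Lemma \ref{diag}, $F^v$ is a section. By \eqref{phi} and the estimates for $r$,
\begin{equation}\label{fv}
\|F^v-P_z\|_{B(z,c_1\rho(z)),\rho(z)}\le C\qquad(z\in Z_v).
\end{equation}

\emph{Step 2: a finite partition of unity.} Let $c_2=c_1/8$. Take $\psi_v$ from Corollary \ref{cut}(b), with $Z=Z_v$ and $\eta=c_2$. On $U^+$ we have $\sum\psi_v\ge1$, and we set $\theta_v=\psi_v/\sum_{v'}\psi_{v'}$.

For $x\in U^+$ let $U_x=U\cap B(x,c_2\rho(x))$. If $\theta_v$ is not identically zero on $U_x$, then some $z\in Z_v$ has $|z-x|<3c_2\rho(x)$. It follows that $\rho(x)/2\le\rho(z)\le2\rho(x)$ and $U_x\subset B(z,c_1\rho(z))$. Thus $F^v$ is defined on all of $U_x$, and $\|F^v-P_x\|_{U_x,\rho(x)}\le C$ by \eqref{fv} and (i). By \eqref{pu}, $F=\sum_v\theta_vF^v$ is therefore a definable section over $U^+$, and
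\begin{equation}\label{fx}
\|F-P_x\|_{U_x,\rho(x)}\le C\qquad(x\in U^+).
\end{equation}

\emph{Step 3: the zero set of $\rho$.} Put $\Pi_x=J_xF$ for $x\in U^+$. For $x\in U\setminus U^+$ put $\Pi_x=P_x$ and $F(x)=P_x(x)$. In both cases $\Pi_x\in K(x)$, and $|\Pi_x-P_x|_{x,\delta}\le C$ for every positive $\delta\ge\rho(x)$. We claim that
\begin{equation}\label{wh}
|\Pi_x-\Pi_{x'}|_{x,|x-x'|}\le C\qquad(x\ne x'\text{ in }U).
\end{equation}
We may assume $\rho(x)\ge\rho(x')$. If $|x-x'|<c_2\rho(x)$, use \eqref{fx} and \eqref{tay} on the convex set $U_x$. Otherwise let $\delta=2|x-x'|/c_2$, so that $\delta\ge\rho(x)+|x-x'|$. Then $\Pi_x-P_x$, $P_x-P_{x'}$ and $P_{x'}-\Pi_{x'}$ are all bounded in $|\cdot|_{x,\delta}$, and \eqref{wh} follows from \eqref{n1}.

Let $f_a(x)=\partial^a\Pi_x(x)$. By \eqref{wh},
\[
f_a(x)=\partial^a\Pi_{x'}(x)+O\big(\omega(|x-x'|)\,|x-x'|^{m-|a|}\big).
\]
So for $|a|<m$ the function $f_a$ is differentiable at each $x'\in U$, with the same gradient there as $\partial^a\Pi_{x'}$. For $|a|=m$ it has modulus of continuity $C\omega$. Hence $F$ is $C^m$ on $U$, $J_xF=\Pi_x$, and $\langle F\rangle_U\le C$.
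\end{proof}

\section{A Second Main Lemma}\label{s6}

We now construct local sections, by downward induction on the amount of freedom in the choice of a jet. Let $\kappa\in(0,1)$ be a small number, to be fixed in terms of $m,n,D$. Put
\[
\mu_\delta(s)=\kappa\,\omega(s)+\omega(\delta)s/\delta.
\]
This is nondecreasing in $s$ and nonincreasing in $\delta$, and
\begin{equation}\label{mu}
\mu_\delta(s)\le2\omega(s)\quad(s\le\delta),\qquad\mu_\delta(\kappa\delta)\le2\kappa\,\omega(\delta).
\end{equation}

For $\ell\ge0$ and $M\ge1$, let $\Gamma_\ell(x,\delta,M)$ be the set of $P$ with the following property: for every $X$ with at most $(N+2)^\ell$ points, there is a field in $\cK$ on $X\cup\{x\}$ with $P^x=P$ and $e\le M\mu_\delta$. This is a convex subset of $K(x)$, definable in $(x,\delta)$. It grows when $\ell$ or $\delta$ decreases, or when $M$ increases.

Let $\cA\subset\cI$ and $P\in\Gamma_\ell(x,\delta,M)$. An \emph{$(\cA,\ell,M)$-frame at} $(x,\delta,P)$ is a family $(Q_a)_{a\in\cA}$ in $\cP^D$ such that
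\[
P\pm Q_a\in\Gamma_\ell(x,\delta,M),\qquad|Q_a|_{x,\delta}\le M,\qquad\big|\det\big([Q_a]^b_{x,\delta}\big)_{a,b\in\cA}\big|\ge1/M.
\]
The empty determinant is $1$. The \emph{weight} of $\cA$ is
\[
\wt\cA=\sum_{a\in\cA}(m+1-|a|)=\sum_{k=0}^m\#\{a\in\cA:|a|\le k\}.
\]
Let $w_*=\wt\cI+1$, and put $\ell_w=2(w_*-w)$ for $0\le w\le w_*$. Let $\cF(w,M)$ be the definable set of triples $(x,\delta,P)$, with $P\in\Gamma_{\ell_w}(x,\delta,M)$, at which there is an $(\cA,\ell_w,M)$-frame for some $\cA$ of weight at least $w$.

\begin{lemma}[Second Main Lemma]\label{second}
There are $\kappa$ and $M_0=1,M_1,\dots,M_{w_*}$, depending only on $m,n,D$, such that the following holds for $0\le w\le w_*$. For $(x_0,\delta_0,P_0)\in\cF(w,M_w)$ there is a section $F$ over $U=B(x_0,\kappa\delta_0/2)$ with $\|F-P_0\|_{U,\delta_0}\le C$. The section depends definably on $(t,x_0,\delta_0,P_0)$, and $C$ is independent of these variables.
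\end{lemma}

\subsection{Moving and Multiplying Jets}

The constants in this subsection depend neither on $\kappa$ nor on the families $\cK$ and $\omega$.

\begin{lemma}\label{move}
Let $P\in\Gamma_{\ell+1}(x,\delta,M)$, $s>0$ and $|x-y|\le s$. Then there is $P'\in\Gamma_\ell(y,\delta,M)$ with $|P'-P|_{y,s}\le M\mu_\delta(s)/\omega(s)$.
\end{lemma}

\begin{proof}
For $X$ with at most $(N+2)^\ell$ points, consider the fields in $\cK$ on $X\cup\{x,y\}$ with $P^x=P$ and $e\le M\mu_\delta$. Their values $P^y$ form a convex set, which is compact because the fibers are closed. Any $N+1$ of these sets meet, since $(N+1)(N+2)^\ell+1\le(N+2)^{\ell+1}$. By Helly's theorem they have a common point $P'$, and the bound on $e(y,x)$ gives the estimate.
\end{proof}

\begin{lemma}\label{mult}
Suppose $P\pm Q\in\Gamma_\ell(x,\delta,M)$ and $|Q|_{x,\delta}\le M$. Let $S(z)=((z-x)/\delta)^\gamma$ with $|\gamma|\le m$. Then $P\pm S\odot_xQ\in\Gamma_\ell(x,\delta,CM)$, with $C=C(m,n)$.
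\end{lemma}

\begin{proof}
Multiplying $S$ by a cutoff, we get a function $\theta$ supported in $B(x,\delta)$ and equal to $S$ near $x$, with $|\theta|\le1$ and $|\partial^\alpha\theta|\le C\delta^{-|\alpha|}$ for $|\alpha|\le m+1$.

Given $X$, write the fields provided for $P\pm Q$ as $(P^z\pm Q^z)$. Both $(P^z)$ and $(Q^z)$ have $e\le M\mu_\delta$. In particular $|Q^z|_{z,\delta}\le CM$ when $|z-x|\le2\delta$. Put $R^z=J_z(\theta Q^z)$, so that $R^x=S\odot_xQ$. By \eqref{pu}, with weights $(1\pm\theta)/2$, the fields $(P^z\pm R^z)$ are in $\cK$. It remains to show that $(R^z)$ has $e\le CM\mu_\delta$.

Let $s=|z-z'|$. We may assume that $z$ or $z'$ lies in $B(x,\delta)$. If $s\le\delta$, write
\[
\partial^a(R^z-R^{z'})(z)=\partial^a\big[\theta(Q^z-Q^{z'})\big](z)+\partial^a\big[\theta Q^{z'}-J_{z'}(\theta Q^{z'})\big](z).
\]
By Leibniz's rule the first term is $O(M\mu_\delta(s)s^{m-|a|})$. The derivatives of order $m+1$ of $\theta Q^{z'}$ are $O(M\omega(\delta)/\delta)$, so the second term is $O(M\omega(\delta)\delta^{-1}s^{m+1-|a|})$. This also obeys the required bound. If $s>\delta$, then $\partial^aR^z(z)$ and $\partial^aR^{z'}(z)$ are each $O(M\omega(\delta)s^{m-|a|})$, and $\omega(\delta)\le\mu_\delta(s)$.
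\end{proof}

Call $\cA$ \emph{monotonic} if $(\alpha,j)\in\cA$ and $|\alpha+\gamma|\le m$ imply $(\alpha+\gamma,j)\in\cA$.

\begin{lemma}\label{mono}
If there is an $(\cA,\ell,M)$-frame at $(x,\delta,P)$, then there is a $(\cB,\ell,M')$-frame there, with $\cB$ monotonic, $\wt\cB\ge\wt\cA$ and $M'=M'(m,n,D,M)$.
\end{lemma}

\begin{proof}
Let $\tilde Q_a(u)=Q_a(x+\delta u)/(\omega(\delta)\delta^m)$, so that $\partial^b\tilde Q_a(0)=[Q_a]^b_{x,\delta}$. Let $\mathcal M$ be the span of the products $u^\gamma\odot_0\tilde Q_a$, which is a submodule. Order $\cI$ lexicographically by $(|\alpha|,j,\alpha_1,\dots,\alpha_n)$. The \emph{initial index} of $Q\neq0$ is the least $b$ with $\partial^bQ(0)\ne0$.

Let $\cB$ be the set of initial indices of the nonzero elements of $\mathcal M$. Multiplication by $u^\gamma$ shows that $\cB$ is monotonic. By Gaussian elimination, $\#\{b\in\cB:|b|\le k\}$ is the rank on $\mathcal M$ of the functionals $Q\mapsto\partial^bQ(0)$ with $b\in\cI$, $|b|\le k$. Those with $b\in\cA$ are independent on $\mathcal M$, so $\wt\cB\ge\wt\cA$. Those with $b\in\cB$ form a coordinate system on $\mathcal M$, so some $\#\cB$ of the products have a nonzero $\cB$-minor.

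Now take the largest absolute value of a $\cB$-minor, over all monotonic $\cB$ with $\wt\cB\ge\wt\cA$ and all choices of $\#\cB$ products. We have shown that this continuous function of $(\tilde Q_a)$ is positive on the compact set
\[
|\partial^b\tilde Q_a(0)|\le M\quad(a\in\cA,\ b\in\cI),\qquad\big|\det(\partial^b\tilde Q_a(0))_{a,b\in\cA}\big|\ge1/M.
\]
So it is at least $c(m,n,D,M)$. By Lemma \ref{mult}, the corresponding products $S\odot_xQ_a$ form the required frame.
\end{proof}

\subsection{Proof of Lemma \ref{second}}

Fix $w<w_*$, and suppose $M_w$ has been chosen. Call a constant \emph{controlled} if it depends only on $m,n,D,M_w$. Steps 1 and 2 below do not use induction. They produce controlled constants $\kappa_w>0$ and $M_{w+1}$, and they are valid for every $\kappa\le\kappa_w$. Starting from $M_0=1$, this defines all the $M_w$ and $\kappa_w$ without reference to $\kappa$. We then fix $\kappa=\min_w\kappa_w$. Step 3 deduces the lemma for $w$ from the lemma for $w+1$. That suffices, because $\cF(w_*,M_{w_*})$ is empty.

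Let $(x_0,\delta_0,P_0)\in\cF(w,M_w)$, and adjoin this triple to the parameter. Put $\ell=\ell_w$. By Lemma \ref{mono} there is an $(\cA,\ell,M)$-frame $(Q_a)$ at the triple, with $\cA$ monotonic, $\wt\cA\ge w$ and $M$ controlled. After a finite partition of the parameter set, $\cA$ is fixed. Let $q=\#\cA$. Because $\cA$ is monotonic, the space
\[
V=\{P\in\cP^D:\partial^aP(y)=0\text{ for all }a\in\cA\}
\]
does not depend on $y$. For $y\in U'=B(x_0,\kappa\delta_0)$ write
\[
\Gamma'(y)=\Gamma_{\ell-1}(y,\delta_0,M)\ \subset\ \Gamma''(y)=\Gamma_{\ell-2}(y,\delta_0,M).
\]

\medskip\noindent\emph{Step 1: a jet and a subspace at each point.}
Suppose $W_y$ is a linear complement of $V$, and $\cB\subset\cI$ has $q$ elements. Write a basis of $W_y$ in the coordinates $[\,\cdot\,]_{y,\delta}$. Let $\Delta_\cB(y,\delta)$ be the absolute value of the ratio of its $\cB$-minor to its $\cA$-minor. This does not depend on the basis, and
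\begin{equation}\label{delta}
\Delta_\cB(y,\delta)=(\delta_0/\delta)^{\wt\cB-\wt\cA}\,\Delta_\cB(y,\delta_0).
\end{equation}

\begin{claim}\label{c1}
There are controlled constants $\kappa_w\in(0,1)$ and $A\ge1$ such that, if $\kappa\le\kappa_w$, then for each $y\in U'$ there are $P_y\in P_0+V$ and a complement $W_y$ of $V$ satisfying:
\begin{itemize}
\item[(a)] $|P_y-P_0|_{y,\delta_0}\le A$;
\item[(b)] $P_y+Q\in\Gamma'(y)$ whenever $Q\in W_y$ and $|Q|_{y,\delta_0}\le1/A$;
\item[(c)] $\Delta_\cB(y,\delta_0)\le A$ for all $\cB$ with $q$ elements.
\end{itemize}
\end{claim}

\begin{proof}
By Lemma \ref{move} with $s=\kappa\delta_0$, each $P\in\Gamma_\ell(x_0,\delta_0,M)$ has a companion $P'\in\Gamma'(y)$ with $|\partial^a(P'-P)(y)|\le M\mu_{\delta_0}(\kappa\delta_0)\,\delta_0^{m-|a|}$ for all $a$. By \eqref{mu}, $|P'-P|_{y,\delta_0}\le2\kappa M$. If $q=0$, let $P_y$ be the companion of $P_0$, and let $W_y=0$.

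Otherwise let $P_a^\pm$ be companions of $P_0\pm Q_a$, and put
\[
\bar P=\frac1{2q}\sum_{a\in\cA}(P_a^++P_a^-),\qquad Q'_a=\frac1{2q}(P_a^+-P_a^-).
\]
By convexity, $\bar P+\sum s_aQ'_a\in\Gamma'(y)$ whenever all $|s_a|\le1$. Also $|\bar P-P_0|_{y,\delta_0}\le2\kappa M$, and \eqref{n2} gives
\[
[qQ'_a]^b_{y,\delta_0}=[Q_a]^b_{x_0,\delta_0}+O(\kappa M)\qquad(a\in\cA,\ b\in\cI).
\]
So for $\kappa$ below a controlled threshold, these coordinates are controlled and the matrix $([Q'_a]^b_{y,\delta_0})_{a,b\in\cA}$ has a controlled inverse. Hence there are $s_a$, bounded by a controlled multiple of $\kappa$, such that $P_y=\bar P+\sum s_aQ'_a$ lies in $P_0+V$. Lower the threshold so that $|s_a|\le1/2$, and let $W_y$ be the span of the $Q'_a$. Then (a)--(c) hold for a large controlled $A$.
\end{proof}

We choose $P_y$ and $W_y$ definably. By \eqref{n1}, (b) also holds with any $\delta\le\delta_0$ in place of $\delta_0$ in the norm.

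\medskip\noindent\emph{Step 2: a dichotomy at each scale.}
Let $y\in U'$ and $0<\delta\le\delta_0$. Call $(y,\delta)$ \emph{free} if at least one of the following holds.
\begin{itemize}
\item[(F1)] $\Delta_\cB(y,\delta)>A$ for some $\cB$.
\item[(F2)] $P_y+R\in\Gamma''(y)$ for some $R\in V$ with $|R|_{y,\delta}\ge1$.
\end{itemize}
By \eqref{delta} and (c), any $\cB$ as in (F1) has $\wt\cB>\wt\cA$. Hence both conditions persist when $\delta$ decreases.

Let $(E_a)_{a\in\cA}$ be the basis of $W_y$ for which $([E_a]^b_{y,\delta})_{a,b\in\cA}$ is the identity matrix. Each remaining coordinate of $E_a$ has the form $\pm\Delta_\cB(y,\delta)$, so
\begin{equation}\label{ea}
|E_a|_{y,\delta}\le A\quad\text{if (F1) fails.}
\end{equation}
Put $M_{w+1}=\max(M,(2A^2)^N)$, and note that $\Gamma''(y)\subset\Gamma_{\ell_{w+1}}(y,\delta,M_{w+1})$.

\begin{claim}\label{c2}
If $(y,\delta)$ is free, there is $\hat P$ with $|\hat P-P_y|_{y,\delta}\le1$ and $(y,\delta,\hat P)\in\cF(w+1,M_{w+1})$.
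\end{claim}

\begin{proof}
Suppose (F1) holds, and choose $\cB$ maximizing $\Delta_\cB(y,\delta)$. Then $\wt\cB>\wt\cA$. Take the basis of $W_y$ whose $\cB$-coordinates form the identity matrix. By maximality, its vectors have $|\cdot|_{y,\delta}\le1$. By (b), dividing them by $A$ gives a $(\cB,\ell_{w+1},M_{w+1})$-frame at $(y,\delta,P_y)$.

Suppose (F1) fails and (F2) holds. By convexity we may assume $|R|_{y,\delta}=1$. Since $R\in V$, we have $|[R]^b_{y,\delta}|=1$ for some $b\notin\cA$. Put $\hat P=P_y+R/2$. Then $\hat P\pm R/2\in\Gamma''(y)$. Also $\hat P\pm E_a/(2A^2)$ is the midpoint of $P_y+R$ and $P_y\pm E_a/A^2$, so it lies in $\Gamma''(y)$ by (b) and \eqref{ea}. The coordinates in $\cA\cup\{b\}$ of the jets $E_a/(2A^2)$ and $R/2$ form a block triangular matrix, with determinant $\pm\frac12(2A^2)^{-q}$. So these jets form an $(\cA\cup\{b\},\ell_{w+1},M_{w+1})$-frame at $(y,\delta,\hat P)$.
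\end{proof}

\begin{claim}\label{c3}
If $(y,\delta)$ is not free, then $|P_y-P_{y'}|_{y,\delta}\le C$ for all $y'\in U'$ with $|y-y'|\le\delta$.
\end{claim}

\begin{proof}
By Lemma \ref{move} and \eqref{mu}, there is $P'\in\Gamma''(y)$ with $|P'-P_{y'}|_{y,\delta}\le2M$. Write $P'-P_{y'}=Q+R'$ with $Q\in W_y$ and $R'\in V$. By \eqref{ea}, $|Q|_{y,\delta}\le2MNA$, and so $|R'|_{y,\delta}\le C$. Let $\lambda=1/(2MNA^2)$. By (b), $P_y-\lambda Q\in\Gamma''(y)$. Therefore $\Gamma''(y)$ contains the convex combination
\[
\frac{\lambda P'+(P_y-\lambda Q)}{1+\lambda}=P_y+\frac{\lambda}{1+\lambda}\,(P_{y'}-P_y+R').
\]
The last term lies in $V$. Since (F2) fails, $|P_{y'}-P_y+R'|_{y,\delta}<1+1/\lambda$, and the claim follows.
\end{proof}

\noindent\emph{Step 3: the induction step.}
Now $\kappa$ is fixed, and we assume the lemma for $w+1$. For $z\in U'$, let $\tau(z)$ be the supremum of the $\delta\le\delta_0$ for which $(z,\delta)$ is free, or $0$ if there are none. Then
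\begin{equation}\label{above}
|P_z-P_y|_{z,\delta}\le C\quad\text{if }y,z\in U',\ \delta>\tau(z)\text{ and }|y-z|\le\delta.
\end{equation}
For $\delta\le\delta_0$ this is Claim \ref{c3}, and for $\delta>\delta_0$ it follows from Claim \ref{c1}(a). Define
\[
\rho_0(x)=\inf_{z\in U'}\big(\tau(z)+|x-z|\big),\qquad\rho=\kappa\rho_0/4.
\]
These functions are definable and $1$-Lipschitz, and $\rho_0\le\tau\le\delta_0$ on $U'$. In particular, $B(x,\rho(x))\subset U'$ for $x\in U$. We check the hypotheses of Lemma \ref{patch}.

Let $y,y'\in U'$, and let $\delta\ge\rho_0(y)+|y-y'|$ be positive. Choose $z\in U'$ with $\tau(z)+|y-z|<2\delta$. Applying \eqref{above} at scale $3\delta$ to both $y$ and $y'$, we get $|P_y-P_{y'}|_{y,\delta}\le C$. By \eqref{n1}, the same holds for $\delta\ge\rho(y)+|y-y'|$ with a larger constant. This is (i).

Let $y\in U'$ with $\rho(y)>0$, and put $\delta=\rho_0(y)/2$. Then $\delta<\tau(y)$, so $(y,\delta)$ is free. Choose $\hat P$ as in Claim \ref{c2}, definably in $y$. The induction hypothesis gives a definable family of sections $F_y$ over $B(y,\kappa\delta/2)=B(y,\rho(y))$, with $\|F_y-\hat P\|_{B(y,\rho(y)),\delta}\le C$. Since $|\hat P-P_y|_{y,\delta}\le1$, this gives (ii).

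Lemma \ref{patch} now provides a definable section $F$ over $U$ with $\langle F\rangle_U\le C$ and $|J_xF-P_x|_{x,\delta_0}\le C$ for $x\in U$. By Claim \ref{c1}(a), $\|F-P_0\|_{U,\delta_0}\le C$. This proves Lemma \ref{second}.\qed

\section{Proof of Lemma \ref{main} (Main Lemma)}

Take $\kappa$ from Lemma \ref{second}, and put $k^\#=(N+2)^{\ell_0+1}$. Multiply the fibers of $\cK$ by $\kappa$. Every set of at most $k^\#$ points then carries a field in $\cK$ with $|P^z|_{z,1}\le1$ and $e\le\kappa\omega\le\mu_1$.

Fix $y\in\R^n$. For $X$ with at most $(N+2)^{\ell_0}$ points, consider the fields in $\cK$ on $X\cup\{y\}$ with $e\le\mu_1$ and $|P^y|_{y,1}\le1$. Their values $P^y$ form a compact convex set, and any $N+1$ of these sets meet. By Helly's theorem and definable choice, there is a definable map $y\mapsto P_y\in\Gamma_{\ell_0}(y,1,1)$ with $|P_y|_{y,1}\le1$.

The empty frame shows that $(y,1,P_y)\in\cF(0,1)$. So Lemma \ref{second} gives a definable family of sections $F_y$ over $B(y,\kappa/2)$, with $\|F_y-P_y\|_{B(y,\kappa/2),1}\le C$.

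Apply Lemma \ref{patch} with $U=U'=\R^n$ and $\rho\equiv\kappa/2$. Hypothesis (ii) has just been verified. Hypothesis (i) holds because, for $\delta\ge\kappa/2+|y-y'|$, we have $|\partial^a(P_y-P_{y'})(y)|\le C\delta^{m-|a|}$ and $\omega(\delta)\ge\kappa/2$. We obtain a definable section $F$ over $\R^n$ with $\|F\|_{\R^n,1}\le C$, and $F/\kappa$ is the required section of the original bundle.

Lemma \ref{main} is proved, and with it Theorems \ref{t1}, \ref{t2} and \ref{t3}.\qed

\end{document}
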